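\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bet}{\boldsymbol\eta}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\mathrm d}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
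\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Gradient models near a convex energy]{The scaling limit of non-convex gradient models near an arbitrary uniformly convex energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider scalar and vector-valued gradient models on $\Z^d$, $d\ge2$, with a measurable potential of quadratic growth. Suppose that the potential is close, on a large ball, to some uniformly convex function. We prove that the surface tension is $C^2$ and that the field converges, on the torus and in infinite volume, to the Gaussian Free Field whose diffusion matrix is the Hessian of the surface tension. The convex function may be arbitrarily far from quadratic, and the potential may have further wells. The conjecture of Giacomin, Olla and Spohn is therefore stable under non-convex perturbation of every uniformly convex model. For potentials of quadratic growth, this extends the low-temperature theorem of Adams and Koller to models that are not close to Gaussian. The proof uses independent replicas instead of the renormalisation group.
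\end{abstract}

\maketitle

\section{Introduction}

A gradient model is a random height function $\phi$ on $\Z^d$ whose energy depends only on its increments. With real heights it describes an interface, and with vector heights an anharmonic crystal. Its formal Hamiltonian is
\begin{equation}
H(\phi)=\sum_x V(\nabla\phi(x)),
\end{equation}
where $V$ is the \emph{potential}. The mean gradient $u$, or \emph{tilt}, is prescribed through the boundary condition, and the free energy per site at that tilt is the \emph{surface tension} $\sigma(u)$. A quadratic $V$ gives the lattice free field. For other potentials one asks whether the large-scale fluctuations are still those of a continuum Gaussian Free Field (GFF), and if so, of which one. Giacomin, Olla and Spohn \cite{GOS} conjectured that the diffusion matrix of the limit is the Hessian $D^2\sigma(u)$.

Uniformly convex potentials are well understood. Funaki and Spohn \cite{FS97} classified the ergodic states by their tilt. The Gaussian limit was obtained by Naddaf and Spencer \cite{NS97} at zero tilt, and in \cite{GOS} at every tilt. Armstrong and Wu \cite{AW} proved that $\sigma$ is $C^2$ and confirmed the conjecture when $V''$ is H\"older continuous.

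Without convexity, two ergodic states may share a tilt, as Biskup and Koteck\'y \cite{BK07} showed. At zero tilt, a GFF limit was nevertheless proved by Biskup and Spohn \cite{BS11} for mixtures of Gaussians, and recently by Buchholz, Cotar and Schweiger \cite{BCS} for a large class of even monotone potentials. Both papers single out non-zero tilt as a hard problem. At high temperature, Cotar, Deuschel and M\"uller \cite{CDM} and Cotar and Deuschel \cite{CD12} recover convexity by a partial integration, and \cite{CD12} obtains a GFF limit at all tilts. These results do not identify the diffusion matrix with $D^2\sigma$.

At low temperature and small tilt, a smooth potential with a non-degenerate minimum becomes almost quadratic after rescaling. Adams, Koteck\'y and M\"uller \cite{AKM}, and the same authors with Buchholz \cite{ABKM}, analysed this regime by the renormalisation group. The limit on the torus is a GFF \cite{Hil16,ABKM}, and Hilger \cite{Hil20} removed the subsequences from that statement. Adams and Koller \cite{AK} then proved the scaling limit in infinite volume and identified its diffusion matrix with $D^2\sigma$, along subsequences and for scalar fields with $V\in C^6$.

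The conjecture is thus known in two separate situations. In \cite{AW} the model may be far from Gaussian, but it must be convex. In \cite{AK} it may be non-convex, but it must be nearly Gaussian already on the scale of the lattice. We prove the conjecture in a neighbourhood of \emph{every} uniformly convex potential. The neighbourhood is taken for locally uniform convergence under two-sided quadratic bounds, so nothing is assumed about derivatives of $V$. One restriction is new compared with \cite{AK}: we do not treat potentials that grow faster than quadratically.

\section{Setting and results}

\subsection{Random gradient fields}

Fix $d\ge2$ and $m\ge1$, and give $\M=\R^{m\times d}$ its Euclidean structure. For $L\ge3$ let $\T_L=(\Z/L\Z)^d$. The gradient $\nabla\phi(x)\in\M$ of $\phi\colon\T_L\to\R^m$ has columns $\phi(x+\mathrm e_i)-\phi(x)$. For a Borel function $V\colon\M\to\R$ and $u\in\M$, we set
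\begin{equation}
\gamma_L^u(\dd\phi)=\frac1{Z_L(u)}\exp\Big(-\sum_{x\in\T_L}V(\eta_x)\Big)\dd\phi,\qquad \eta_x=\nabla\phi(x)+u,
\end{equation}
where $\dd\phi$ is Euclidean volume on $\{\sum_x\phi(x)=0\}$. The inverse temperature is absorbed into $V$. The finite volume surface tension is $\sigma_L(u)=-L^{-d}\log Z_L(u)$.

By periodic extension, $\gamma_L^u$ is a law for $\eta$ on $\Z^d$. We say that such laws converge \emph{locally} if the expectations of all bounded measurable functions of finitely many $\eta_x$ converge.

\subsection{Scaling limits}

For a finitely supported $\M$-valued lattice function $h$, write
\[
\eta(h)=\sum_xh_x\cdot(\eta_x-u),\qquad |h|^2=\sum_x|h_x|^2 .
\]
Let $\mathbb D$ be either $\T^d=(\R/\Z)^d$, with lattice $\T_L$ and $\eps=1/L$, or $\R^d$, with lattice $\Z^d$. Finitely supported lattice functions $h_\eps$ \emph{approximate} $h\in L^2(\mathbb D;\M)$ if the step functions $x\mapsto\eps^{-d/2}h_\eps(\lfloor x/\eps\rfloor)$ converge to $h$ in $L^2$ as $\eps\to0$. For a positive definite symmetric operator $\ba$ on $\M$, put
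\begin{equation}
\cQ_{\ba}(h)=\sup_{g\in C_c^\infty(\mathbb D;\R^m)}\int_{\mathbb D}\big(2h\cdot\nabla g-\nabla g\cdot\ba\nabla g\big).
\end{equation}
With $f=\dv h$, this equals $(f,(-\dv\ba\nabla)^{-1}f)$, the variance of the GFF with diffusion matrix $\ba$ tested against $f$. Both observables studied in \cite{AK} are of the form $\eta(h_\eps)$, on the torus after a summation by parts.

\subsection{Main results}

Call $V_0\in C^1(\M)$ \emph{$K$-convex} if $K^{-1}\le D^2V_0\le K$ in the sense of distributions. Given $K\ge1$ and $\delta\in(0,1)$, we assume:
\begin{equation}\label{E:A}
\begin{cases}
K^{-1}|z|^2-K\le V(z)\le K|z|^2+K\quad\text{for all }z\in\M;\\
|V-V_0|\le\delta\text{ on }\{|z|\le1/\delta\}\text{ for a $K$-convex $V_0$ with }V_0(0)=0,\ DV_0(0)=0.
\end{cases}
\end{equation}
Let $\mathbb B$ be the open unit ball of $\M$. Other tilts are reached by translating $V$ and subtracting an affine function.

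\begin{theorem}[Surface tension and infinite volume state]\label{T:state}
For every $K\ge1$ there are $\delta_0>0$ and $C<\infty$, depending only on $d,m,K$, such that the following hold whenever $V$ satisfies \eqref{E:A} with $\delta=\delta_0$.
\begin{enumerate}
\item As $L\to\infty$, $\sigma_L$ converges locally uniformly on $\mathbb B$ to a function $\sigma\in C^2(\mathbb B)$ with $C^{-1}\le D^2\sigma\le C$.
\item For $u\in\mathbb B$, $\gamma_L^u$ converges locally to a translation-invariant ergodic gradient Gibbs measure $\mu^u$ with tilt $u$.
\item Under $\gamma_L^u$ and under $\mu^u$, we have $\E e^{\eta(h)}\le Ce^{C|h|^2}$ for all $h$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Torus scaling limit]\label{T:torus}
Let $V$ be as in Theorem~\ref{T:state} and $u\in\mathbb B$. If $h_{1/L}$ approximates $h\in L^2(\T^d;\M)$, then
\[
\lim_{L\to\infty}\E_{\gamma_L^u}\big[e^{\eta(h_{1/L})}\big]=\exp\Big(\tfrac12\cQ_{D^2\sigma(u)}(h)\Big).
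\]
\end{theorem}

\begin{theorem}[Infinite volume scaling limit]\label{T:IV}
Let $V$ be as in Theorem~\ref{T:state} and $u\in\mathbb B$. If $h_\eps$ approximates $h\in L^2(\R^d;\M)$, then
\[
\lim_{\eps\to0}\E_{\mu^u}\big[e^{\eta(h_\eps)}\big]=\exp\Big(\tfrac12\cQ_{D^2\sigma(u)}(h)\Big).
\]
\end{theorem}

Restoring the inverse temperature $\beta$ gives three regimes.

\begin{cor}\label{C:regimes}
Let $V_1$ be $K$-convex and $V$ Borel. In each of the following cases, the conclusions of Theorems \ref{T:state}--\ref{T:IV} hold for the potential $\beta V$ in a neighbourhood of $u$, with constants that may depend on $\beta$.
\begin{enumerate}[(a)]
\item \emph{All tilts.} $\beta\sup|V-V_1|$ is at most a positive constant depending only on $d,m,K$, and $u$ is arbitrary.
\item \emph{All temperatures.} $V-V_1$ is bounded and vanishes at infinity, $\beta>0$ is arbitrary, and $|u|$ is large enough, depending on $\beta$, $V$ and $V_1$.
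\item \emph{Low temperature.} $V\le C(1+|z|^2)$, $V=V_1$ near a compact set $\mathcal K$, and for some $c>0$,
\[
V(z)\ge V(u)+DV(u)(z-u)+c|z-u|^2\quad\text{for all }u\in\mathcal K,\ z\in\M .
\]
Here $u\in\mathcal K$ and $\beta\ge\beta_0(V,\mathcal K)$.
\end{enumerate}
\end{cor}

\begin{remark}
\begin{enumerate}[(a)]
\item The contrast $K$ is arbitrary, so these models need not be close to any Gaussian. This can persist at low temperature. In case (c), $V$ may behave near its minimum like $\sum_i\big((z_i)_+^2+100(z_i)_-^2\big)$, which is unchanged by rescaling, and have other wells further out.
\item A potential that satisfies the assumptions of \cite{AK} and has at most quadratic growth falls under case (c), with $\mathcal K$ a small closed ball about $0$. For these potentials we recover the two main theorems of \cite{AK} without subsequences.
\item It is natural to expect that the upper bound in \eqref{E:A} can be dropped. We have not proved this, so potentials such as quartic polynomials, which \cite{AK} allows, are not covered. The bound is needed to dominate $V$ by a convex function with bounded Hessian in Lemma~\ref{L:split}.
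\item Theorem~\ref{T:state} makes no claim about Gibbs measures that are not limits of the torus measures.
\end{enumerate}
\end{remark}

\section{Key ideas}

We write the Boltzmann weight as a log-concave weight plus a small non-negative remainder, and call the sites that carry the remainder \emph{defects}. Mixture representations also underlie \cite{BS11,BCS}. The obstacle they meet at non-zero tilt is that the conditional mean of the field, given the mixture variables, is unknown.

To remove this mean we take $N$ independent replicas. We condition on their average, on the positions of the defects, and on the gradients at the defects \emph{up to a permutation of the replicas}. The differences between the replicas then have mean zero by symmetry. Duplicating the variables is a classical device; for gradient models see \cite{She05}. The price is that the conditional law is a mixture over permutations, and is not log-concave.

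Convexity is restored in Sections \ref{S:cells} and \ref{S:convex}. We group the defects into well-separated clusters, in the manner of Fr\"ohlich and Spencer \cite{FrS}, and integrate out a large neighbourhood of each. Partial integration is also how convexity is gained in \cite{CDM,CD12}. Here, Widman's hole-filling argument \cite{Wid} shows that the boundary of the neighbourhood hardly feels which permutation was chosen. This works at any contrast, and the losses are summable over nested neighbourhoods.

It remains to show that defects are sparse (Section~\ref{S:moments}). A group of defects could in principle be sustained by a stress that the rest of the system exerts on it. Under the conditioning, however, that stress acts on all replicas alike, while most replicas are typical near the group because they are independent of the one under study. For large $N$ this excludes the scenario and yields a moment bound that improves itself.

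Sections \ref{S:IV} and \ref{S:hom} treat the resulting convex model in a random environment. We use the Helffer--Sj\"ostrand representation, as in \cite{NS97}, and a subadditive quantity, as in \cite{AW}. Section~\ref{S:proofs} transfers the conclusions to a single replica.

\section{Defects, clusters and cells}\label{S:cells}

\subsection{Defects and replicas}

\begin{lemma}\label{L:split}
Put $\lambda=1/K$ and $\omega=\lambda/2$. There is $\Lambda=\Lambda(d,m,K)\ge1$ with the following property. Given $\kappa>0$, if \eqref{E:A} holds with $\delta$ small enough, then
\begin{equation}\label{E:split}
w:=e^{2\delta-V}=e^{-U}+k,\qquad 0\le k(z)\le\kappa e^{-\omega|z|^2},
\end{equation}
where $U\in C^2(\M)$, $U(0)=0$, $DU(0)=0$ and $\lambda\le D^2U\le\Lambda$.
\end{lemma}

\begin{proof}
After mollifying $V_0$ and subtracting an affine function, we may assume $V_0\in C^2$ and $|V-V_0|\le2\delta$ on $\{|z|\le1/\delta\}$. Fix a smooth convex $\Theta\ge0$ with bounded Hessian that vanishes for $|z|\le\frac12$ and is at least $2|z|^2$ for $|z|\ge1$. Let $U(z)=V_0(z)+K\delta^{-2}\Theta(\delta z)$. Then $U\ge V-2\delta$ everywhere, so $k\ge0$. For $|z|\le1/(2\delta)$ we have $k\le(e^{4\delta}-1)e^{-\omega|z|^2}$. Otherwise, $k\le w\le e^{2\delta+K-1/(8K\delta^2)}e^{-\omega|z|^2}$.
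\end{proof}

From now on the weight is any $w=e^{-U}+k$ with these properties, $\kappa\le1$, and all tilts satisfy $|u|\le1$. Constants $C$ may depend on $d,m,\lambda,\Lambda$, but not on $L$, $u$ or $\kappa$. Since $e^{-\Lambda|z|^2/2}\le w\le2e^{-\omega|z|^2}$, comparison with Gaussian integrals gives $\E\exp(\frac\omega2\sum_x|\eta_x|^2)\le C^{L^d}$. Translation invariance and Jensen's inequality yield
\begin{equation}\label{E:first}
\E\eta_x=u,\qquad\E|\eta_x|^2\le C_0 .
\end{equation}
Given $\eta$, let the \emph{labels} $n_x\in\{0,1\}$ be independent with $\P(n_x=1)=k(\eta_x)/w(\eta_x)$. In the joint law, a site has weight $k$ if its label is $1$ and weight $e^{-U}$ otherwise.

Take $N\ge2$ independent labelled replicas, and write $\bet_x=(\eta_x^1,\dots,\eta_x^N)$. We include the linear part in the heights $\phi^i$, so that $\nabla\phi^i=\eta^i$. Let $\bar\phi$ be their average, $\bar\eta=\nabla\bar\phi$, and $y=(\phi^i-\bar\phi)_{i\le N}$. The field $y$ takes values in $\sE=\{y\in(\R^m)^N:\sum_iy^i=0\}$, and
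\[
|\bet_x|^2=N|\bar\eta_x|^2+|\nabla y(x)|^2 .
\]
For $N=2$ we identify $y$ isometrically with $(\phi^1-\phi^2)/\sqrt2$. The set of \emph{defects} is $S=\{x:n_x^i=1\text{ for some }i\}$. Each $x\in S$ carries the mark $b_x=1+\lfloor|\bet_x|\rfloor$.

\subsection{Clusters}

A \emph{marked set} $\Gamma$ is a set of lattice points with positive integer marks $b_x$. It \emph{occurs} if it is contained in $S$ with the same marks. Its \emph{strength} is $B(\Gamma)=\sum_{x\in\Gamma}b_x$. For a large parameter $P$, to be fixed in Proposition~\ref{P:convex}, put
\[
s(B)=e^{P\sqrt B},\qquad s(\Gamma)=s(B(\Gamma)).
\]
Distances are measured in the maximum norm. Starting from the partition of a finite marked set into points, merge two parts whenever
\begin{equation}\label{E:merge}
\dist(\Gamma,\Gamma')\le\min\{s(\Gamma),s(\Gamma')\}^{10}.
\end{equation}
Any partition in which no two parts satisfy \eqref{E:merge} is coarser than each intermediate partition. The outcome is therefore the finest such partition, whatever the order of merging. We call its parts \emph{clusters}. A \emph{polymer} is a marked set that forms a single cluster on its own; every cluster is one. We write $\Gamma\sim x$ if $\dist(x,\Gamma)\le s(\Gamma)^{10}$.

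\begin{lemma}\label{L:count}
Let $P\ge2$. Every polymer satisfies $\diam\Gamma\le s(\Gamma)^8$. The number of polymers $\Gamma\sim x$ of strength $B$ is at most $C(d,P)^B$.
\end{lemma}

\begin{proof}
At each merger, join a closest pair of points. This produces a spanning tree with fewer than $B$ edges, each of length at most $s(B/2)^{10}$. The first claim follows.

Let $B_1\le B_2$ be the strengths of the two parts in a merger. Since $\sqrt{B_1+B_2}-\sqrt{B_2}\le\frac12\sqrt{B_1}$, induction shows that the sum of $\sqrt{B_1}$ over all mergers is at most $4(B-\sqrt B)$. So the product of the edge lengths is at most $e^{40PB}$. For a given rooted plane tree, the number of assignments of edge vectors with this property is at most
\[
e^{40P(d+1)B}\Big(\sum_{v\in\Z^d\setminus\{0\}}|v|_\infty^{-d-1}\Big)^B .
\]
There are at most $4^B$ trees, $2^B$ choices of marks for each, and $(3s(B)^{10})^d$ positions for the root.
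\end{proof}

\subsection{Cells}

We call $x$ a \emph{site} when it indexes a term $\nabla y(x)$. Its \emph{vertices} are $x,x+\mathrm e_1,\dots,x+\mathrm e_d$. A vertex of a set $R$ of sites is \emph{interior} if all sites of which it is a vertex lie in $R$. The other vertices of $R$ form its boundary $\partial R$.

Take any subfamily of the clusters, all with $s(\Gamma)^{10}<L$. We build a partition of the sites into \emph{cells}, starting from single sites and treating the clusters in order of increasing strength. When $\Gamma$ is treated, the current cells that meet $\{x:\dist(x,\Gamma)\le s(\Gamma)^9\}$ are united into a new cell $R(\Gamma)$. We call them its \emph{constituents}. The cells that remain at the end are \emph{maximal}.

\begin{lemma}\label{L:cells}
Let $P\ge7$ and $s=s(\Gamma)$. The cell $R(\Gamma)$ lies within distance $2s^9$ of $\Gamma$. Each constituent $R'$ satisfies $\diam R'\le\dist(R',\Gamma)/100$. It is either a single site, or a cell $R(\Gamma')$ with $s(\Gamma')\le2s^{9/10}<s$. The sites of $\Gamma$ are single-site constituents.
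\end{lemma}

\begin{proof}
Let $\Gamma'$ be an earlier cluster and $s'=s(\Gamma')$. By induction, $\diam R(\Gamma')\le5s'^9$ and $\dist(R(\Gamma'),\Gamma)>s'^{10}-2s'^9\ge500s'^9$. If $R(\Gamma')$ is a constituent, this distance is at most $s^9$, so $s'^{10}\le2s^9$. All the claims follow.
\end{proof}

In particular, cells are connected and do not wind around the torus. Clusters of equal strength have disjoint cells, so their order is irrelevant. Every cluster of the family that meets a cell is contained in it, and all its vertices are interior.

\section{Restoring convexity}\label{S:convex}

\subsection{The quenched model}

Let $\Omega_L$ be the event that all clusters of $S$ have $s(\Gamma)^{10}<L$. The \emph{environment} $\xi$ consists of $\bar\phi$, the marked set $S$ and, for each cluster $\Gamma$, the orbit of $\nabla y|_\Gamma$ under permutations of the replicas. At a defect, the weight is $\prod_ie^{-U(\eta_x^i)}$ times the factor $\prod_i(we^U)(\eta_x^i)-1$. This factor and the mark $b_x$ are constant on orbits, and distinct clusters have no common vertex. Hence, on $\Omega_L$, the law of $y$ modulo constants, given $\xi$, is proportional to
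\begin{equation}\label{E:quenched}
\sum_{(j_\Gamma)}\exp\Big(-\sum_xU_x(\nabla y(x))\Big)\,\dd y\,\Big|_{\{\nabla y=z_\Gamma^{j_\Gamma}\text{ on }\Gamma\text{ for all }\Gamma\}} .
\end{equation}
Here $U_x(z)=\sum_iU(\bar\eta_x+z^i)$, the $z_\Gamma^j$ list the orbit, and $\dd y$ is Euclidean volume on the indicated affine space. If the tilts of the replicas agree, this law is invariant under permutations, so $\nabla y$ has mean zero.

In this section we study \eqref{E:quenched} for any family of clusters as above, under the sole assumptions
\begin{equation}\label{E:data}
U_x\in C^2(\sE^d),\qquad\lambda_0:=\lambda/4\le D^2U_x\le\Lambda,\qquad\sum_{x\in\Gamma}|z_\Gamma^j(x)|\le B(\Gamma),
\end{equation}
where the $z_\Gamma^j$ are finitely many restrictions to $\Gamma$ of gradient fields.

For a cell $R$, boundary data $g\colon\partial R\to\sE$ and a source $h\colon R\to\sE^d$, define
\[
e^{-F_R(g,h)}=\sum_{(j_\Gamma)_{\Gamma\subset R}}\int\exp\Big(-\sum_{x\in R}\big[U_x(\nabla y(x))-h_x\cdot\nabla y(x)\big]\Big)\dd y .
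\]
The integral is over the interior values of $y$, subject to $y=g$ on $\partial R$ and to the constraints in \eqref{E:quenched}. The function $F_R$ is $C^2$, concave in $h$, and unchanged when a constant is added to $g$. We omit $h$ when it is zero. For $\psi\colon\partial R\to\sE$, let $\cD_R(\psi)$ be the minimum of $\sum_{x\in R}|\nabla\psi(x)|^2$ over all extensions of $\psi$. It is attained by the discrete harmonic extension.

\subsection{Log-concave measures}

We use the following standard results. Part (1) is Pr\'ekopa's theorem; see \cite{BL76}. Part (2) is the Helffer--Sj\"ostrand representation \cite{HS94,NS97}, in which the usual smoothness assumptions are removed by mollification.

\begin{lemma}\label{L:HS}
Let $X$ be a subspace of a finite-dimensional space that carries a semi-definite inner product, definite on $X$. Let $H\in C^2$ have bounded Hessian and be uniformly convex along $X$. Put $G(y_0)=-\log\int_Xe^{-H(y_0+y)}\dd y$, and let $\nu\propto e^{-H}$ on $y_0+X$. With $\partial_a$ the derivatives along an orthonormal basis of $X$, define
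\[
\cE(v,v')=\E_\nu\Big[D^2H(v,v')+\sum_a\langle\partial_av,\partial_av'\rangle\Big].
\]
\begin{enumerate}
\item If $H$ is convex, then so is $G$. This needs no regularity of $H$.
\item For $F\in H^1(\nu)$ there is a unique $v_F\in H^1(\nu;X)$ such that $\cE(v_F,v)=\E_\nu DF(v)$ for all $v\in H^1(\nu;X)$. It satisfies $\Cov_\nu(F,F')=\E_\nu DF'(v_F)$ for $F'\in H^1(\nu)$.
\end{enumerate}
\end{lemma}

Part (2) gives $|\E_\nu DF(v)|^2\le\Var_\nu(F)\,\cE(v,v)$. It also gives the Brascamp--Lieb bound $\Var_\nu F\le\mathrm{Lip}(F)^2/c$ when $D^2H\ge c$ on $X$. Differentiating under the integral, we obtain
\begin{equation}\label{E:hess}
D^2G(\psi,\psi')=\E_\nu D^2H(\psi,\psi')-\Cov_\nu\big(DH(\psi),DH(\psi')\big)=\cE(v,\psi'),
\end{equation}
where $v=\psi-v_{DH(\psi)}$ minimises $\cE$ on $\psi+H^1(\nu;X)$.

\subsection{Convexity of the cell energies}

Put $W_0=2/\lambda_0$. Let $W_R=W_0$ if $R$ is a single site, and $W_R=W_0s(\Gamma)$ if $R=R(\Gamma)$.

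\begin{prop}\label{P:convex}
If $P$ is large enough, depending only on $d,\lambda,\Lambda$, then for every cell $R$ and at every point $(g,h)$,
\begin{equation}\label{E:convex}
\begin{aligned}
D^2F_R\big((\psi,\dot h),(\psi,\dot h)\big)&\ge\tfrac14\lambda_0\cD_R(\psi)-W_R|\dot h|^2,\\
D^2F_R\big((\psi,0),(\psi,0)\big)&\le2\Lambda\cD_R(\psi).
\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
For a single site, Young's inequality gives \eqref{E:convex} with $\lambda_0/2$ and $\Lambda$ in place of $\lambda_0/4$ and $2\Lambda$. We show by induction on $B=B(\Gamma)$ that it holds for $R=R(\Gamma)$ with the constants
\[
\tfrac12\lambda_0-\sum_{j\le B}\delta_j\quad\text{and}\quad\Lambda+\sum_{j\le B}\delta_j,\qquad\delta_j=Cj^3s(j)^{-\alpha}.
\]
In this proof, $C$ and $\alpha>0$ depend only on $d,\lambda,\Lambda$. For large $P$ we thus have $\sum_j\delta_j\le\lambda_0/4$.

Write $s=s(\Gamma)$. By Lemma~\ref{L:cells}, the constituents $R'$ of $R$ satisfy \eqref{E:convex} with the constants $\lambda',\Lambda'$ of stage $B-1$ and with the weight $W'=2W_0s^{9/10}$. Let $Y$ be the union of their boundaries. For $y\colon Y\to\sE$, let $\hat y$ be the extension that is harmonic in each $R'$, and put
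\begin{equation}\label{E:norm}
H(y,h)=\sum_{R'}F_{R'}(y,h),\qquad\|y\|^2=\sum_{R'}\cD_{R'}(y)=\sum_{x\in R}|\nabla\hat y(x)|^2 .
\end{equation}
Let $X$ consist of the functions on $Y$ that vanish on $\partial R$ and have zero gradient on $\Gamma$. Define $G(y_0,h)$ as in Lemma~\ref{L:HS}, and extend functions on $\partial R$ to $Y$ by zero.

Summing $z_\Gamma^j$ along paths, we find $\zeta^j$ supported on the vertices of $\Gamma$, with gradient $z_\Gamma^j$ on $\Gamma$ and $|\zeta^j|\le\sqrt d\,B$. Hence $\|\zeta^j\|^2\le CB^3$. Up to a constant factor,
\begin{equation}\label{E:mix}
e^{-F_R(g,h)}=\sum_je^{-G(g+\zeta^j,h)} .
\end{equation}

\emph{Step 1: Hole filling.} Fix $(y_0,h)$ and $\psi\colon\partial R\to\sE$, and let $v$ minimise $\cE$ on $\psi+H^1(\nu;X)$. Put
\begin{equation}\label{E:I}
I_x(v)=\E_\nu\Big[|\nabla\hat v(x)|^2+\sum_a|\nabla\partial_a\hat v(x)|^2\Big].
\end{equation}
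By \eqref{E:norm}, $\cE$ is a sum of forms $\cE_{R'}$, and $\cE_{R'}(v,v)$ is comparable to $\sum_{x\in R'}I_x(v)$. Let $Q(r)$ be the cube of radius $r$ about a fixed point of $\Gamma$, and let $\Phi(r)=\sum_{x\in Q(r)}I_x(v)$.

For an integer $r\in[2s^8,s^9/5]$, choose $0\le\chi\le1$ equal to $1$ on $Q(3r)$ and to $0$ off $Q(4r)$, with $|\nabla\chi|\le C/r$. Let $c$ be the (random) average of $\hat v$ over the annulus $Q(5r)\setminus Q(r)$. The restriction $v'$ of $\chi(\hat v-c)$ to $Y$ belongs to $H^1(\nu;X)$, so $\cE(v,v')=0$.

Constituents on whose vertices $\chi\equiv1$ contribute $\cE_{R'}(v,v)$ to this identity, and they cover $Q(r)$. Those with $\chi\equiv0$ contribute nothing. The others have diameter at most $r/20$ by Lemma~\ref{L:cells}, so they lie in the annulus. The annulus is connected because $d\ge2$. The Poincar\'e inequality on it, applied to $\hat v$ and to each $\partial_a\hat v$, bounds their total contribution by $C(\Phi(5r)-\Phi(r))$. Thus $\Phi(r)\le\frac C{C+1}\Phi(5r)$, and iteration gives
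\begin{equation}\label{E:hole}
\Phi(20s^8)\le Cs^{-\alpha}\cE(v,v).
\end{equation}
The same argument, for the plain Dirichlet energy, applies to the harmonic extension of $\psi$ to all of $R$. Its energy in $Q(20s^8)$ is at most $Cs^{-\alpha}\cD_R(\psi)$.

\emph{Step 2: A single term of \eqref{E:mix}.} The function $H+\frac12W'|h|^2-\frac12\lambda'\dist(y,X)^2$ is convex, where the distance refers to $\|\cdot\|$. The last two terms are constant along $X$. Lemma~\ref{L:HS}(1) therefore gives, for all $\psi_0\colon Y\to\sE$,
\begin{equation}\label{E:Glower}
D^2G\big((\psi_0,\dot h),(\psi_0,\dot h)\big)\ge\lambda'\cD_R(\psi_0|_{\partial R})-W'|\dot h|^2 .
\end{equation}
For the upper bound, let $\tilde\psi$ be the harmonic extension of $\psi$ to $R$. Form $\chi$ and $c$ as in Step 1, with $r=\lceil2s^8\rceil$ and $\tilde\psi$ in place of $\hat v$. The function $\tilde\psi-\chi(\tilde\psi-c)$ has zero gradient on $\Gamma$ and energy at most $(1+Cs^{-\alpha})\cD_R(\psi)$. Using it as a competitor in \eqref{E:hess}, we get
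\begin{equation}\label{E:Gupper}
D^2G\big((\psi,0),(\psi,0)\big)=\cE(v,v)\le(\Lambda'+Cs^{-\alpha})\cD_R(\psi).
\end{equation}

\emph{Step 3: The mixture.} Let $\zeta=\zeta^j-\zeta^{j'}$. Only sites in $Q(2s^8)$ have a vertex in the support of $\zeta$, and each of them is a single-site constituent. By \eqref{E:hess}, \eqref{E:hole} and \eqref{E:Gupper},
\[
\big|D^2G\big((\psi,0),(\zeta,0)\big)\big|^2=|\cE(v,\zeta)|^2\le CB^3s^{-\alpha}\cD_R(\psi).
\]
The form $D^2G+W'|\dot h|^2$ is non-negative by \eqref{E:Glower}, and $G$ is concave in $h$. The Cauchy--Schwarz inequality for this form gives
\[
\big|D^2G\big((0,\dot h),(\zeta,0)\big)\big|^2\le W'|\dot h|^2\,\Lambda'\|\zeta\|^2\le CB^3W'|\dot h|^2 .
\]
Put $G_j=G(g+\zeta^j,h)$. Integrating these bounds along the segment from $\zeta^{j'}$ to $\zeta^j$, we find
\[
|DG_j(\psi,\dot h)-DG_{j'}(\psi,\dot h)|^2\le CB^3\big(s^{-\alpha}\cD_R(\psi)+W'|\dot h|^2\big).
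\]
By \eqref{E:mix}, $D^2F_R$ is the mean of $D^2G_j$ minus the variance of $DG_j$, both under the probabilities proportional to $e^{-G_j}$. Together with \eqref{E:Glower} and \eqref{E:Gupper}, this completes the induction, since $(1+CB^3)W'\le W_0s$ for large $P$.
\end{proof}

We fix $P$ from now on. Let $W_x$ be the weight of the maximal cell that contains $x$.

\begin{cor}\label{C:quenched}
If $\nabla y$ has mean zero under \eqref{E:quenched}, then
\[
\E\exp\Big(\sum_xh_x\cdot\nabla y(x)\Big)\le\exp\Big(\frac12\sum_xW_x|h_x|^2\Big).
\]
In particular, the variance of $\sum_xh_x\cdot\nabla y(x)$ is at most $\sum_xW_x|h_x|^2$.
\end{cor}

\begin{proof}
Integrate $\exp(-\sum_RF_R)$, with the sum over maximal cells, over the boundary values modulo constants. By \eqref{E:convex} and Lemma~\ref{L:HS}(1), the function $\frac12\sum W_x|h_x|^2-\log\E e^{\sum h\cdot\nabla y}$ is convex in $h$. It vanishes at $h=0$ together with its derivative.
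\end{proof}

We may also unite several cells into one and integrate out the vertices that become interior. By Lemma~\ref{L:HS}(1) and \eqref{E:hess}, the resulting energy still satisfies
\begin{equation}\label{E:elliptic}
\tfrac14\lambda_0\cD_R\le D^2F_R\le2\Lambda\cD_R .
\end{equation}

\section{Moment estimates}\label{S:moments}

Put $\theta=\omega/4$ and $f_x=e^{\theta|\eta_x|^2}(1+\kappa^{-1/2}n_x)$. For $M\ge1$, consider the statement
\begin{equation}\label{E:H}
\E\prod_{x\in A}f_x\le M^{|A|}\quad\text{for all }A\subset\T_L .\tag{$\mathrm H_M$}
\end{equation}

\begin{prop}\label{P:moments}
There are $M_0$ and $\kappa_0>0$ such that, for $\kappa\le\kappa_0$ and all $L$ and $u$, the statement $(\mathrm H_{M_0})$ holds and
\begin{equation}\label{E:subg}
\E e^{\eta(h)}\le Ce^{C|h|^2}\quad\text{for all }h.
\end{equation}
\end{prop}

Fix an integer $N\ge\Lambda(1+8/\omega)$. By Lemma~\ref{L:count}, we can fix $q\in(0,1)$ such that
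\begin{equation}\label{E:q}
\sum_{\Gamma\sim x}W_0s(\Gamma)(2q)^{B(\Gamma)}\le1,
\end{equation}
where the sum is over polymers. The indicator that $x$ is a defect with mark $b$ is at most $\sqrt\kappa\,e^{-\theta(b-1)^2}\prod_if_x^i$. So if \eqref{E:H} holds and $\kappa$ is small, depending on $M$, every marked set $\Gamma$ satisfies
\begin{equation}\label{E:peierls}
\P(\Gamma\text{ occurs})\le q^{B(\Gamma)} .
\end{equation}

Given $A\subset\T_L$ and $h\colon\T_L\to\M$, put
\[
a=|A|+|h|^2+1,\qquad t(\Gamma)=W_0s(\Gamma)\sum_{x:\,\Gamma\sim x}|h_x|^2 .
\]
Call a polymer \emph{open} if $\Gamma\sim x$ for some $x\in A$, or $s(\Gamma)^{10}\ge L$, or $t(\Gamma)>1$. Otherwise call it \emph{closed}. Let $T$ be the sum of $t(\Gamma)$ over the closed clusters of $S$.

\begin{lemma}\label{L:surgery}
There is a constant $C_1$, and for each $M\ge1$ a number $\kappa(M)>0$, with the following property. Suppose that $\kappa\le\kappa(M)$ and that \eqref{E:H} holds. Then for all $A$ and $h$ there is an event $\cT$, depending only on replicas $3,\dots,N$, such that $\P(\cT)\ge\frac12$ and
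\begin{equation}\label{E:surgery}
\E\Big[\one_{\cT}\prod_{x\in A}f_x^1\;e^{\eta^1(h)-\eta^2(h)-T}\Big]\le e^{C_1a}.
\end{equation}
\end{lemma}

\begin{proof}
All constants $C$ below are independent of $M$.

\emph{Step 1: Open polymers.} A polymer with $s(\Gamma)^{10}\ge L$ satisfies $\Gamma\sim x$ for every $x$. Hence \eqref{E:q} shows that the sum of $q^{B(\Gamma)}$ over open polymers is at most $a$. Let $\cO$ range over collections of disjoint open polymers, with total strength $B(\cO)$ and union $O$. Then
\begin{equation}\label{E:gen}
\sum_{\cO}q^{B(\cO)}\le e^a .
\end{equation}
Suppose that $\Gamma$ is a closed cluster and that another cluster $\Gamma'$ comes within distance $2s(\Gamma)^9$ of it. Since \eqref{E:merge} fails, $s(\Gamma')^{10}<2s(\Gamma)^9$. Thus $\Gamma'\sim x$ implies $\Gamma\sim x$, and $\Gamma'$ is closed too. Consequently, in the partition built from the closed clusters, every site of $A$ and of an open cluster is a maximal cell on its own.

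\emph{Step 2: The event $\cT$.} Put $M'=\log(M^N/q)$. Let $\cT$ be the event that
\begin{gather*}
\sum_{i\ge3}\sum_{x\in A}|\eta_x^i|^2\le4NC_0|A|,\\
\theta\sum_{i\ge3}\sum_{x\in O}|\eta_x^i|^2\le M'B(\cO)+a+2\quad\text{for all }\cO .
\end{gather*}
The first condition fails with probability at most $\frac14$, by \eqref{E:first}. The second fails with probability at most $e^{-2}$, by \eqref{E:H} and \eqref{E:gen}. So $\P(\cT)\ge\frac12$.

\emph{Step 3: Replacing the weights.} We split \eqref{E:surgery} according to the collection $\cO$ of open clusters of $S$. Fix $\cO$ and put $A^+=A\cup O$. No site of $A\setminus O$ is a defect. Let $\cG$ be the family of marked sets $S'$, disjoint from $A^+$, for which the open clusters of $S'\cup O$ are exactly the members of $\cO$. Note that $T$ is a function of $S'=S\setminus O$.

Sum over the labels on $A^+$, absorbing the factors $f_x^1$ into the weights. A site of $A\setminus O$ then has weight at most $e^{-\omega|\bet_x|^2/2}$. A site of $O$ carries at least one factor $k$ and satisfies $|\bet_x|\ge b_x-1$. Its weight is therefore at most
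\[
2^{N+1}\sqrt\kappa\,e^{-\omega(b_x-1)^2/4}\,e^{-\omega|\bet_x|^2/2}.
\]
Moreover,
\[
\one_{\cT}\le\exp\Big(Ca+CM'B(\cO)-N\sum_{i\ge3}\sum_{x\in A^+}|\eta_x^i|^2\Big).
\]
By the Cauchy--Schwarz inequality,
\[
N^2|\bar\eta_x|^2\le\Big(\frac8\omega+1\Big)\Big(\frac\omega4|\eta_x^1|^2+\frac\omega4|\eta_x^2|^2+N\sum_{i\ge3}|\eta_x^i|^2\Big).
\]
Our choice of $N$ thus gives
\[
\frac\omega2|\bet_x|^2+N\sum_{i\ge3}|\eta_x^i|^2\ge\frac{N\Lambda}2|\bar\eta_x|^2+\frac\omega4|\nabla y(x)|^2 .
\]
Let $\mathsf m$ be the measure obtained from the law of the replicas by discarding the labels on $A^+$ and giving each $x\in A^+$ the weight $\exp(-\frac{N\Lambda}2|\bar\eta_x|^2-\frac\omega4|\nabla y(x)|^2)$. We keep the normalisation $Z_L(u)^N$. The contribution of $\cO$ to \eqref{E:surgery} is at most
\begin{equation}\label{E:contr}
e^{Ca}\prod_{x\in O}\Big(2^{N+1}\sqrt\kappa\,e^{CM'b_x-\omega(b_x-1)^2/4}\Big)\int_{\{S'\in\cG\}}e^{\eta^1(h)-\eta^2(h)-T}\,\dd\mathsf m .
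\end{equation}

\emph{Step 4: The remaining integral.} Condition $\mathsf m$ on $\bar\phi$, on $S'\in\cG$, and on the orbits at the closed clusters. The conditional law has the form \eqref{E:quenched}, with $U_x=\frac\omega4|\cdot|^2$ on $A^+$. It satisfies \eqref{E:data} and is invariant under permutations. Corollary~\ref{C:quenched}, with the source $(h,-h,0,\dots,0)$, bounds the conditional expectation of $e^{\eta^1(h)-\eta^2(h)}$ by
\[
\exp\Big(\sum_xW_x|h_x|^2\Big)\le e^{W_0|h|^2+T}.
\]
The integral in \eqref{E:contr} is therefore at most $e^{W_0|h|^2}\mathsf m(S'\in\cG)$.

By Step 1, $W_x=W_0$ on $A^+$. The same corollary then bounds the conditional expectation of $|\nabla y(x)|^2$ by $C$ for $x\in A^+$. Since $\sum_iU(\eta_x^i)\le\frac{N\Lambda}2|\bar\eta_x|^2+\frac\Lambda2|\nabla y(x)|^2$, Jensen's inequality gives
\[
1\ge\P(S\in\cG)\ge\int_{\{S'\in\cG\}}e^{-\frac\Lambda2\sum_{x\in A^+}|\nabla y(x)|^2}\dd\mathsf m\ge e^{-C|A^+|}\,\mathsf m(S'\in\cG).
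\]
Choose $\kappa(M)$ so small that $2^{N+1}\sqrt\kappa\,e^{C+CM'b-\omega(b-1)^2/4}\le q^b$ for all $b\ge1$ and $\kappa\le\kappa(M)$. Then \eqref{E:contr} is at most $e^{Ca}q^{B(\cO)}$, and \eqref{E:gen} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:moments}]
Put $M_0=2e^{2C_1}$ and take $h=0$ in Lemma~\ref{L:surgery}. Since $\cT$ is independent of the first replica, \eqref{E:H} implies $(\mathrm H_{M_0})$ whenever $\kappa\le\kappa(M)$.

Fix $L$, $u$ and $\kappa\le\kappa(2M_0)$. For $\tau\in[0,1]$, let $M(\tau)$ be the least $M\ge1$ for which \eqref{E:H} holds for the weight $e^{-U}+\tau k$. This is finite and continuous in $\tau$. At $\tau=0$ there are no defects, so the lemma applies with arbitrarily small $\kappa$ and gives $M(0)\le M_0$. For every $\tau$, the bound $M(\tau)\le2M_0$ implies $M(\tau)\le M_0$. Hence $M(1)\le M_0$.

Let $\kappa_0\le\kappa(2M_0)$ be small enough for the lemma and \eqref{E:peierls} to hold with $M=M_0$, and take $A=\emptyset$. For closed polymers, $e^{t(\Gamma)}\le1+2t(\Gamma)$. Expanding the product over clusters and using \eqref{E:peierls} and \eqref{E:q}, we get
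\[
\E e^T\le\exp\Big(2\sum_\Gamma t(\Gamma)q^{B(\Gamma)}\Big)\le e^{2|h|^2}.
\]
By the independence of $\cT$ from the first two replicas, the Cauchy--Schwarz inequality and \eqref{E:surgery},
\[
\tfrac12\,\E e^{(\eta^1(h)-\eta^2(h))/2}\le e^{C_1a/2+|h|^2}.
\]
Jensen's inequality in the second replica gives \eqref{E:subg}.
\end{proof}

From now on, $\kappa\le\kappa_0$ and we use only \emph{two} replicas, whose tilts may differ. The proof of \eqref{E:peierls} applies to them. With \eqref{E:q}, it yields
\begin{equation}\label{E:tail}
\P\big(\text{some polymer }\Gamma\sim x\text{ with }B(\Gamma)\ge B\text{ occurs}\big)\le2^{-B}.
\end{equation}
Hence $\P(\Omega_L)\to1$. The weight $W_x$ and the diameter of the maximal cell at $x$ have moments of all orders, uniformly in $L$. We also note that \eqref{E:subg} implies
\begin{equation}\label{E:var}
\E\,\eta(h)^2\le C|h|^2 .
\end{equation}

\section{The infinite volume state}\label{S:IV}

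A \emph{limit state with tilt $u$} is a local limit of measures $\gamma_{L_j}^{u_j}$ with $L_j\to\infty$ and $u_j\to u$. Every such sequence has a locally convergent subsequence. Indeed, the gradients near a given cube are tight. When the surrounding gradients are bounded, the conditional density of the heights in the cube is bounded, because $e^{-U}\le w\le2$. The densities of the local marginals are thus uniformly integrable, and the Dunford--Pettis theorem applies. Limit states are translation-invariant and have mean $u$. They inherit the DLR equations and the bounds of Section~\ref{S:moments}.

On $\Z^d$, define the clusters as the increasing limit of the clusters of $S\cap[-j,j]^d$. By \eqref{E:tail}, all clusters and maximal cells are almost surely finite. The construction is also \emph{almost local}, on $\Z^d$ and on $\T_L$. Suppose that no polymer of strength at least $B$ occurs with $\Gamma\sim x$ for some $x$ in a given set $Q$. Then the maximal cells that meet $Q$ can be computed from the restriction of $S$ to the $10s(B)^{10}$-neighbourhood of $Q$. This is because all clusters entering their construction lie in that neighbourhood, and restriction leaves them intact and can only split the others.

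Write $\tau_x$ for translations and $Q_\rho$ for the cube of radius $\rho$ about the origin.

\begin{lemma}\label{L:unique}
Let $\eta^1$ and $\eta^2$ be independent samples of two limit states with the same tilt. For every bounded Lipschitz local function $F$,
\[
\lim_{\rho\to\infty}\ \sup_{|c_x|\le1}\E\Big|\rho^{-d}\sum_{x\in Q_\rho}c_x\big(F(\tau_x\eta^1)-F(\tau_x\eta^2)\big)\Big|=0 .
\]
\end{lemma}

\begin{proof}
Put $G_x=F(\tau_x\eta^1)-F(\tau_x\eta^2)$. Given $\xi$, this is an odd function of $y$. Let $Y$ be the set of boundary vertices of maximal cells. By the DLR equations, the cells are independent given $\xi$ and $y|_Y$.

Fix $r$. Call $x$ \emph{regular} if the maximal cells on which $G_x$ depends have diameter at most $r$ and all their vertices in $Q_\rho$. The expected fraction of irregular points in $Q_\rho$ vanishes as $\rho\to\infty$ and then $r\to\infty$. For regular $x$, we may replace $G_x$ by $\tilde G_x=\E[G_x\mid\xi,y|_Y]$. By conditional independence, the resulting error in the average is at most $C(r)\rho^{-d/2}$ in $L^2$.

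The function $\tilde G_x$ is odd. We claim that it is $C(r)$-Lipschitz for the seminorm $(\sum_R\cD_R)^{1/2}$, where the sum is over the cells on which $G_x$ depends. Given a variation $\psi$ of the boundary values, extend it to be constant in the interior of each cell and equal there to one of its boundary values. Then $\nabla\psi=0$ on the clusters, and $\sum|\nabla\psi|^2\le C(r)\sum\cD_R(\psi)$. Shifting the integration variables gives
\[
D\tilde G_x(\psi)=\E\,DG_x(\psi)-\Cov\Big(G_x,\sum_{x'}DU_{x'}(\nabla\psi(x'))\Big),
\]
with conditional expectations and with $x'$ ranging over these cells. The variance of the last sum is
\[
\E\sum_{x'} D^2U_{x'}(\nabla\psi,\nabla\psi)-\sum_RD^2F_R(\psi,\psi)\le\Lambda\sum_{x'}|\nabla\psi(x')|^2 .
\]
This proves the claim.

Define $H$ and $\|\cdot\|$ as in \eqref{E:norm}, summing over the maximal cells with a boundary vertex in $Q_\rho$. The function $\bar G=\rho^{-d}\sum_{x\text{ regular}}c_x\tilde G_x$ is odd, with Lipschitz constant at most $C(r)\rho^{-d/2}$. Condition on $\xi$ and on $y|_{Y\setminus Q_\rho}$ modulo constants, and let $g$ be any extension of these values to $Y$. Let $X$ be the space of functions supported in $Y\cap Q_\rho$, and let $\nu_t\propto e^{-H}$ on $tg+X$. The conditional law is $\nu_1$.

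Since $H$ is even, $\E_{\nu_0}\bar G=0$. By \eqref{E:elliptic} and the Brascamp--Lieb bound, $\Var_{\nu_1}\bar G\le C(r)\rho^{-d}$ and
\[
\Big|\frac{\dd}{\dd t}\E_{\nu_t}\bar G\Big|=\big|\E_{\nu_t}D\bar G(g)-\Cov_{\nu_t}(\bar G,DH(g))\big|\le C(r)\rho^{-d/2}\|g\| .
\]
It remains to show that $\E\inf_g\|g\|^2=o(\rho^d)$. Take $g=(1-\chi)(y-y(0))$, where $\chi$ is supported in $Q_\rho$, equals $1$ on $Q_{(1-\iota)\rho}$, and has gradient $O(1/(\iota\rho))$. The tilts agree, so \eqref{E:var}, applied along a path, gives $\E|y(x)-y(0)|^2\le C|x|$. The sites outside $Q_\rho$ that belong to the cells under consideration contribute $o(\rho^d)$, by \eqref{E:tail} and the moment bounds. Therefore
\[
\E\|g\|^2\le C\iota\rho^d+C\iota^{-2}\rho^{d-1}+o(\rho^d),
\]
and $\iota>0$ is arbitrary.
\end{proof}

Taking $c_x=1$ shows that the limit state with tilt $u$ is unique. We denote it by $\mu^u$. It follows that
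\begin{equation}\label{E:conv}
\gamma_L^{u_L}\to\mu^u\quad\text{locally whenever }u_L\to u .
\end{equation}
Averaging over $\eta^2$ in Lemma~\ref{L:unique} gives, under $\mu^u$,
\begin{equation}\label{E:LLN}
\lim_{\rho\to\infty}\ \sup_{|c_x|\le1}\E\Big|\rho^{-d}\sum_{x\in Q_\rho}c_x\big(F\circ\tau_x-\E F\big)\Big|=0 .
\end{equation}
By approximation in $L^1$, this extends to all integrable $F$. In particular, $\mu^u$ is ergodic.

Property \eqref{E:LLN} passes to products of independent fields. For a product function, condition on one factor and absorb it into the weights $c_x$; linear combinations of such functions are dense. The labels can be generated from independent uniform variables. Hence \eqref{E:LLN} holds for the labelled pair of replicas too.

\section{Homogenisation}\label{S:hom}

In this section $L\to\infty$, and the tilts of the two replicas both converge to $u$. The symbol $\E$ refers to the pair on $\T_L$ conditioned on $\Omega_L$, and $\E_\infty$ refers to two independent samples of $\mu^u$. We identify $p\in\M$ with the linear function $x\mapsto px$.

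\subsection{The homogenised matrix}

For a rectangle $Q$ of sites, let $Q^\circ$ be the union of the maximal cells contained in $Q$, regarded as one cell. Define the random bilinear form
\[
a(Q)(p,p')=D^2F_{Q^\circ}(p,p'),
\]
evaluated at the boundary values of $y$. Linear functions are harmonic, so \eqref{E:elliptic} gives $\frac14\lambda_0|Q^\circ|\le a(Q)\le2\Lambda|Q^\circ|$. If all sides of $Q$ are at least $\ell$, then $\E|Q\setminus Q^\circ|\le C|Q|/\ell$ by \eqref{E:tail}.

The form $a(Q)$ is bounded. By almost locality, it agrees with a local function of the labelled pair outside an event of arbitrarily small probability, uniformly in $L$. Hence \eqref{E:conv} implies that expectations of continuous functions of finitely many $a(Q)$ converge to their values under $\E_\infty$.

Let $Q_1,\dots,Q_j$ be disjoint rectangles in a rectangle $Q$. The set $Q^\circ$ is the union of the cells $Q_i^\circ$ and of some maximal cells. Put $J_Q(p)=\sum_RDF_R(p)$, where the sum is over all these cells. Let $\Var_Q$ denote the variance given $\xi$ and the values of $y$ at all vertices that are not interior to $Q^\circ$. By \eqref{E:hess} and \eqref{E:elliptic},
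\begin{equation}\label{E:subadd}
\E\Var_QJ_Q(p)+\E a(Q)(p,p)\le\sum_i\E a(Q_i)(p,p)+2\Lambda|p|^2\,\E\Big|Q\setminus\bigcup_iQ_i^\circ\Big| .
\end{equation}
The same holds for $\E_\infty$.

Fill a large rectangle $Q$, up to a small fraction of its volume, with translates of a fixed rectangle $Q_1$ whose shortest side is $\ell$. Then \eqref{E:subadd} shows that, as all sides of $Q$ tend to infinity,
\[
\limsup_Q|Q|^{-1}\E_\infty a(Q)(p,p)\le|Q_1|^{-1}\E_\infty a(Q_1)(p,p)+C|p|^2/\ell .
\]
Consequently, the limit
\begin{equation}\label{E:a}
\ba=\ba_u=\lim_Q|Q|^{-1}\E_\infty a(Q)
\end{equation}
exists, and $\lambda_0/4\le\ba\le2\Lambda$.

\subsection{Smooth functions are approximate solutions}

Fix $\ell$. Partition each coordinate circle of $\T_L$ into intervals of length $\ell$ or $\ell+1$. This gives a grid of \emph{boxes} $Q$. We now work with the partition into the cells $Q^\circ$ and the remaining maximal cells, which we call \emph{crossing}.

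Let $Y$ be the set of boundary vertices of these cells, and define $H$, $\|\cdot\|$ and $\hat y$ as in \eqref{E:norm}. Let $X$ be the space of functions on $Y$ modulo constants. Given $\xi$, the law $\nu_\xi$ of $y|_Y$ is proportional to $e^{-H}$ on a translate of $X$. For measurable $v=v(\xi,y)$ with $v(\xi,\cdot)\in H^1(\nu_\xi;X)$, put
\[
\tn v^2=\sum_x\E I_x(v),
\]
with $I_x$ as in \eqref{E:I}. By \eqref{E:elliptic}, this is comparable to $\E\,\cE(v,v)$.

We consider two situations. Either $\eps=1/L$ and $g$ is a smooth periodic function plus a linear one, or $\eps\to0$, $\eps L\to\infty$ and $g\in C_c^\infty(\R^d;\R^m)$. In both cases, let $g_\eps(x)=\eps^{d/2-1}g(\eps x)$ and $h_\eps=\ba\nabla g_\eps$.

\begin{lemma}\label{L:hom}
In both situations,
\[
\lim_{\ell\to\infty}\ \limsup_{L\to\infty}\ \sup_{\tn v\le1}\Big|\E\Big[D^2H(g_\eps,v)-\sum_xh_\eps(x)\cdot\nabla\hat v(x)\Big]\Big|=0 .
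\]
\end{lemma}

\begin{proof}
We use scales $\ell\ll r\ll\rho$, and let $L$, $\rho$, $r$ and $\ell$ tend to infinity in this order. Constants may depend on $g$. Note that $\nabla g_\eps=O(\eps^{d/2})$, that $\nabla^2g_\eps=O(\eps^{d/2+1})$, and that both vanish outside $O(\eps^{-d})$ sites.

Let $(\chi_\alpha)$ be a partition of unity on $\T_L$ with $|\nabla^j\chi_\alpha|\le C\rho^{-j}$ for $j\le2$. Choose it so that $\chi_\alpha$ is supported in a rectangle $Q^\alpha$, at distance at least $\rho$ from its complement. We take the $Q^\alpha$ to be unions of boxes, with sides comparable to $\rho$ and with bounded overlap. Let $c_\alpha$ be the average of $\hat v$ over $Q^\alpha$, and write
\[
\hat v=\bar v+\sum_\alpha v_\alpha,\qquad\bar v=\sum_\alpha\chi_\alpha c_\alpha,\qquad v_\alpha=\chi_\alpha(\hat v-c_\alpha).
\]
The Poincar\'e inequality, applied to $\hat v$ and to each $\partial_a\hat v$, gives
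\begin{equation}\label{E:poinc}
\sum_\alpha\Big(\tn{v_\alpha}^2+\E\sum_x|\nabla v_\alpha|^2\Big)+\E\sum_x\big(|\nabla\bar v|^2+\rho^2|\nabla^2\bar v|^2\big)\le C .
\end{equation}

First discard from $D^2H(g_\eps,v)=\sum_RD^2F_R(g_\eps,v)$ the cells of diameter at least $\rho/2$. By \eqref{E:elliptic} and the Cauchy--Schwarz inequality, their contribution is at most $C(\E\sum|\nabla g_\eps(x)|^2)^{1/2}$, with the sum over the sites of such cells. This vanishes as $\rho\to\infty$.

\emph{The terms $v_\alpha$.} The remaining cells that meet the support of $v_\alpha$ lie in $Q^\alpha$. Let $p_\alpha$ be the value of $\nabla g_\eps$ at a point of $Q^\alpha$. Replacing $\nabla g_\eps$ by $p_\alpha$ in the term belonging to $v_\alpha$ causes a total error $O(\eps\rho)$. After this replacement the part involving $h_\eps$ vanishes, because $\sum_x\nabla v_\alpha(x)=0$.

Call $\alpha$ \emph{bad} if a discarded cell meets $Q^\alpha$. This depends only on $\xi$, and by \eqref{E:tail} its probability vanishes as $\rho\to\infty$. Since $\sum_\alpha|Q^\alpha||p_\alpha|^2\le C$, the Cauchy--Schwarz inequality and \eqref{E:poinc} show that the bad indices are negligible.

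If $\alpha$ is not bad, $v_\alpha$ is supported in the interior of $(Q^\alpha)^\circ$. Its term is the derivative of $J_{Q^\alpha}(p_\alpha)$ in the direction $v_\alpha$, where $J_{Q^\alpha}$ is formed from the boxes in $Q^\alpha$. Apply Lemma~\ref{L:HS}(2) to the conditional law inside $(Q^\alpha)^\circ$. The form $\cE$ for this law involves derivatives only along a subspace of $X$, so its expectation at $v_\alpha$ is at most $C\tn{v_\alpha}^2$. The expectation of the term is therefore at most
\[
C\big(\E\Var_{Q^\alpha}J_{Q^\alpha}(p_\alpha)\big)^{1/2}\,\tn{v_\alpha}
\]
in absolute value. By \eqref{E:subadd} and \eqref{E:a}, the expected variance is $o(1)|Q^\alpha||p_\alpha|^2$ in our limit. This is uniform in $\alpha$, since only finitely many shapes occur for fixed $\ell$ and $\rho$. Summing with \eqref{E:poinc}, we see that these terms are negligible too.

\emph{The term $\bar v$.} Each site lies in a crossing cell with a probability whose average over a box is $O(1/\ell)$. So the crossing cells contribute $O(\ell^{-1/2})$. Group the boxes into rectangular blocks $\mathsf B$ with sides comparable to $r$. Let $p_{\mathsf B}$ and $p'_{\mathsf B}$ be the averages of $\nabla g_\eps$ and $\nabla\bar v$ over $\mathsf B$. By \eqref{E:poinc}, replacing both gradients by their averages costs $O(\eps r+r/\rho)$. We are left with
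\[
\E\sum_{\mathsf B}\Big(\sum_{Q\subset\mathsf B}a(Q)-|\mathsf B|\ba\Big)(p_{\mathsf B},p'_{\mathsf B}).
\]
By the Cauchy--Schwarz inequality, its square is at most
\[
C\max_{\mathsf B}\E\Big||\mathsf B|^{-1}\sum_{Q\subset\mathsf B}a(Q)-\ba\Big|^2 .
\]
Let $L\to\infty$. For each of the $2^d$ shapes of box, apply \eqref{E:LLN} with $c_x$ the indicator of the corners of the boxes of that shape in $\mathsf B$. Since $a(Q)/|Q|$ is bounded, this and \eqref{E:a} show that the maximum vanishes as $r\to\infty$ and then $\ell\to\infty$.
\end{proof}

\section{Proofs of the main results}\label{S:proofs}

Choose $\delta_0$ so that Lemma~\ref{L:split} holds with $\kappa=\kappa_0$. Replacing $e^{-V}$ by $w$ changes $\sigma_L$ only by a constant.

\subsection{Identifying the Hessian of the surface tension}

\begin{proof}[Proof of Theorem~\ref{T:state}]
Parts (2) and (3) were proved in Sections \ref{S:moments} and \ref{S:IV}. We prove (1), and show in addition that
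\begin{equation}\label{E:ident}
D^2\sigma(u)=\ba_u .
\end{equation}

\emph{Step 1: Existence of $\sigma$.} Let $u_L\to u$. For the potential $\frac\lambda2|z|^2$, the convergence of $\sigma_L(u_L)$ follows from the Fourier representation of the Gaussian integral. We interpolate from this potential to $U$ linearly, and then from $e^{-U}$ to $w$ through $w_\tau=e^{-U}+\tau k$. All the intermediate weights satisfy our standing assumptions.

Along the first path, the derivative of $\sigma_L$ is $\E[U(\eta_0)-\frac\lambda2|\eta_0|^2]$. It is bounded, and it converges by \eqref{E:conv} and the moment bounds. Along the second path, the derivative is
\[
-\E\big[k(\eta_0)/w_\tau(\eta_0)\big]=-\tau^{-1}\P(n_0=1).
\]
This converges by \eqref{E:conv}. By Proposition~\ref{P:moments}, with $\tau\kappa$ in place of $\kappa$, it is $O(\tau^{-1/2})$. Dominated convergence shows that $\sigma_L(u_L)$ has a limit $\sigma(u)$ depending only on $u$. As this holds for every sequence $u_L\to u$, the function $\sigma$ is continuous and the convergence is locally uniform.

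\emph{Step 2: Second differences.} Let $u_L\to u\in\mathbb B$ and $|p|\le1$. Give the two replicas the tilts $u_L\pm tp/\sqrt2$, so that $\bar\phi$ has tilt $u_L$ and $y$ has tilt $tp$. Write $\P_t$ for their law, and $\E_t$ for expectation conditioned on $\Omega_L$. On $\Omega_L$ no cluster winds around the torus, so the set of possible environments does not depend on $t$. Disintegrating, we get
\begin{equation}\label{E:ZZ}
Z_L\big(u_L+tp/\sqrt2\big)\,Z_L\big(u_L-tp/\sqrt2\big)\,\P_t(\Omega_L)=\int e^{-G_\xi(t)}\pi_L(\dd\xi).
\end{equation}
The measure $\pi_L$ does not depend on $t$, and $e^{-G_\xi(t)}$ is the total mass of \eqref{E:quenched}. For any $\ell$, this mass is a multiple, independent of $t$, of $\int_Xe^{-H(tp+y)}\dd y$. Thus $G_\xi$ is even and $C^2$, with $0\le G_\xi''\le2\Lambda L^d$.

Let $t=t_L\to0$. By \eqref{E:hess},
\[
\E_tG_\xi''(t)=\E_tD^2H(p,p)-\sup_v\E_t\big[2D^2H(p,v)-\cE(v,v)\big].
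\]
Divide by $L^d$, and let $L\to\infty$ and then $\ell\to\infty$. The first term tends to $\ba_u(p,p)$ by \eqref{E:a}, the crossing cells contributing $O(1/\ell)$. The second tends to zero by Lemma~\ref{L:hom} with $g=p$, because $h_\eps$ is then constant and $\sum_xh_\eps\cdot\nabla\hat v=0$. Hence
\begin{equation}\label{E:Gpp}
L^{-d}\,\E_{t_L}G_\xi''(t_L)\longrightarrow\ba_u(p,p).
\end{equation}
Since this holds for all sequences $u_L\to u$, a diagonal argument shows that $u\mapsto\ba_u$ is continuous.

Fix $\tau\in(0,1]$ and put $t_L=\tau L^{-d/2}$. For $0\le t\le t_L$ we have $0\le G_\xi(t)-G_\xi(0)\le\Lambda\tau^2$. So the law of $\xi$ under $\E_t$ has density $1+O(\tau^2)$ with respect to its law under $\E_0$. As \eqref{E:Gpp} holds for every sequence tending to zero, it holds uniformly for $t\le t_L$. Therefore
\begin{align*}
-\log\E_0e^{-(G_\xi(t_L)-G_\xi(0))}&=\int_0^{t_L}(t_L-t)\,\E_0G_\xi''(t)\,\dd t+O(\tau^4)\\
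&=\tfrac12\tau^2\ba_u(p,p)+O(\tau^4)+o(1).
\end{align*}
We insert this into \eqref{E:ZZ} and use $\P_t(\Omega_L)\to1$. With $\iota_L=t_L/\sqrt2$, we obtain
\begin{equation}\label{E:second}
\frac{\sigma_L(u_L+\iota_Lp)+\sigma_L(u_L-\iota_Lp)-2\sigma_L(u_L)}{\iota_L^2}=\ba_u(p,p)+O(\tau^2)+o(1).
\end{equation}

\emph{Step 3: Conclusion.} Since the sequence $u_L$ was arbitrary and $\ba_u$ is continuous, \eqref{E:second} holds locally uniformly in $u_L=u$. Integrate it against $\vartheta\in C_c^\infty(\mathbb B)$ and move the second difference onto $\vartheta$. Letting $L\to\infty$ and then $\tau\to0$ gives
\[
\int\sigma\,D^2\vartheta(p,p)\,\dd u=\int\vartheta\,\ba_u(p,p)\,\dd u .
\]
So the continuous function $\sigma$ has the continuous distributional Hessian $\ba_u$. This proves that $\sigma\in C^2$, together with \eqref{E:ident} and the bounds on $D^2\sigma$.
\end{proof}

\subsection{Characterising the scaling limits}

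\begin{proof}[Proof of Theorems \ref{T:torus} and \ref{T:IV}]
Give both replicas the tilt $u$. We begin with $h_\eps=\ba\nabla g_\eps$ on $\T_L$, in either situation of Lemma~\ref{L:hom}, with $g$ periodic in the first. Put
\[
\cQ=\int\nabla g\cdot\ba\nabla g=\cQ_{\ba}(\ba\nabla g),\qquad\Xi=\sum_xh_\eps\cdot\nabla y,\qquad\hat\Xi=\sum_xh_\eps\cdot\nabla\hat y .
\]

\emph{Step 1: Removing the interior variables.} For a cell $R$ of the partition in Section~\ref{S:hom}, let $\Pi_R$ be the orthogonal projection, in $\ell^2(R)$, onto the gradients of functions supported in its interior. Then $\nabla(y-\hat y)=\Pi_R\nabla y$ on $R$. Hence $\Xi-\hat\Xi=\sum_xh'_x\cdot\nabla y(x)$, where $h'=\Pi_Rh_\eps$ on $R$ depends only on $\xi$. The projection annihilates constants, so
\[
\sum_{x\in R}|h_x'|^2\le C|R|(\diam R)^2\eps^{d+2}.
\]
It also vanishes on cells that miss the support of $h_\eps$. By Corollary~\ref{C:quenched} and \eqref{E:tail},
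\begin{equation}\label{E:sweep}
\E(\Xi-\hat\Xi)^2\le\E\sum_xW_x|h_x'|^2\le C(\ell)\eps^2 .
\end{equation}
Likewise, $\sum_xh_\eps\cdot\nabla\hat g_\eps=\sum_x(h_\eps-h')\cdot\nabla g_\eps$ converges to $\cQ$ in $L^2$.

\emph{Step 2: The difference of two replicas.} We use Stein's method in the form of \cite{Cha}. Let $v=v_{\hat\Xi}$ be given by Lemma~\ref{L:HS}(2) for $\nu_\xi$. The function $g_\eps$ does not depend on $y$, so for all $v'$,
\[
\E\,\cE(g_\eps-v,v')=\E\Big[D^2H(g_\eps,v')-\sum_xh_\eps\cdot\nabla\hat v'\Big].
\]
Taking $v'=g_\eps-v$, Lemma~\ref{L:hom} shows that $\tn{g_\eps-v}\to0$ as $L\to\infty$ and then $\ell\to\infty$. By Step 1, the random variable $\Sigma=\sum_xh_\eps\cdot\nabla\hat v$ tends to $\cQ$ in $L^1$ in the same limit.

By symmetry, $\E[\hat\Xi\mid\xi]=0$. The covariance formula in Lemma~\ref{L:HS}(2) thus gives
\[
\frac{\dd}{\dd t}\E e^{it\hat\Xi}=-t\,\E\big[\Sigma e^{it\hat\Xi}\big]=-t\cQ\,\E e^{it\hat\Xi}+O\big(|t|\,\E|\Sigma-\cQ|\big).
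\]
We integrate this and use \eqref{E:sweep} and $\P(\Omega_L)\to1$. It follows that $\Xi=(\eta^1(h_\eps)-\eta^2(h_\eps))/\sqrt2$ converges in law to a centred Gaussian with variance $\cQ$.

\emph{Step 3: One replica.} By \eqref{E:subg}, the variables $\eta(h_\eps)$ have uniformly bounded exponential moments of every order. Any subsequential limit is therefore centred. By Step 2, the difference of two independent copies of it is Gaussian with variance $2\cQ$. Cram\'er's theorem \cite{Cra} states that independent summands of a Gaussian variable are Gaussian. So the limit is a centred Gaussian with variance $\cQ$.

This settles the case $h=\ba\nabla g$ on the torus. In infinite volume, use \eqref{E:conv} to choose $L=L(\eps)\ge\eps^{-2}$ so large that the laws of $\eta(h_\eps)$ under $\gamma_L^u$ and $\mu^u$ are within L\'evy distance $\eps$. The same limit then holds under $\mu^u$.

\emph{Step 4: General test functions.} By the Helmholtz decomposition, the fields $\ba\nabla g+h^0$ are dense in $L^2(\mathbb D;\M)$. Here $g$ is as above, and the columns of $h^0$ are $h_i^0=\sum_j\partial_jA_{ij}$ for a smooth compactly supported antisymmetric $A$, plus a constant if $\mathbb D=\T^d$. The part $h^0$ does not change $\cQ_{\ba}$. If we discretise it using backward differences of $A$, summation by parts gives $\eta(h_\eps^0)=0$.

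The form $\cQ_{\ba}$ is continuous on $L^2$, and \eqref{E:var} controls the error made in approximating $h$. Hence $\eta(h_\eps)$ converges in law to a centred Gaussian with variance $\cQ_{\ba}(h)$, for every $h$ and every approximating family. The Laplace transforms converge by \eqref{E:subg}, and \eqref{E:ident} identifies $\ba$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:regimes}]
Put
\[
\tilde V(z)=\beta\big[V(u+\beta^{-1/2}z)-V_1(u)-\beta^{-1/2}DV_1(u)z\big],
\]
and define $V_0$ by the same formula with $V_1$ in place of $V$. Then $V_0$ is $K$-convex, $V_0(0)=0$ and $DV_0(0)=0$. On the torus, the linear term sums to a constant. So the model with potential $\beta V$ and tilt $u+\beta^{-1/2}z$ is the model with potential $\tilde V$ and tilt $z$, with the fluctuations multiplied by $\beta^{-1/2}$. It suffices to check \eqref{E:A} for $\tilde V$.

In case (a), $|\tilde V-V_0|\le\beta\sup|V-V_1|$ everywhere, so \eqref{E:A} holds with $2K$ in place of $K$ once this bound is small enough. In case (b), the first line of \eqref{E:A} holds with a constant independent of $u$, and $\tilde V-V_0\to0$ locally uniformly as $|u|\to\infty$. In case (c), $c|z|^2\le\tilde V(z)\le C|z|^2$ uniformly in $u\in\mathcal K$ and $\beta$. Moreover, $\tilde V=V_0$ on a ball whose radius is proportional to $\sqrt\beta$.
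\end{proof}

\begin{thebibliography}{ABKM19}

\bibitem[ABKM19]{ABKM} \textsc{S.~Adams, S.~Buchholz, R.~Koteck\'y} and \textsc{S.~M\"uller}, Cauchy--Born rule from microscopic models with non-convex potentials, arXiv:1910.13564.

\bibitem[AK23]{AK} \textsc{S.~Adams} and \textsc{A.~Koller}, Characterising the infinite volume scaling limit of gradient models with non-convex energy, arXiv:2306.12226, version of November 2024.

\bibitem[AKM16]{AKM} \textsc{S.~Adams, R.~Koteck\'y} and \textsc{S.~M\"uller}, Strict convexity of the surface tension for non-convex potentials, arXiv:1606.09541.

\bibitem[AW22]{AW} \textsc{S.~Armstrong} and \textsc{W.~Wu}, $C^2$ regularity of the surface tension for the $\nabla\phi$ interface model, Comm. Pure Appl. Math. \textbf{75}, 349--421 (2022).

\bibitem[BK07]{BK07} \textsc{M.~Biskup} and \textsc{R.~Koteck\'y}, Phase coexistence of gradient Gibbs states, Probab. Theory Relat. Fields \textbf{139}, 1--39 (2007).

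\bibitem[BS11]{BS11} \textsc{M.~Biskup} and \textsc{H.~Spohn}, Scaling limit for a class of gradient fields with nonconvex potentials, Ann. Probab. \textbf{39}, 224--251 (2011).

\bibitem[BL76]{BL76} \textsc{H.J.~Brascamp} and \textsc{E.H.~Lieb}, On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation, J. Funct. Anal. \textbf{22}, 366--389 (1976).

\bibitem[BCS26]{BCS} \textsc{S.~Buchholz, C.~Cotar} and \textsc{F.~Schweiger}, Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian Free Field, arXiv:2608.14526.

\bibitem[Cha09]{Cha} \textsc{S.~Chatterjee}, Fluctuations of eigenvalues and second order Poincar\'e inequalities, Probab. Theory Relat. Fields \textbf{143}, 1--40 (2009).

\bibitem[CD12]{CD12} \textsc{C.~Cotar} and \textsc{J.-D.~Deuschel}, Decay of covariances, uniqueness of ergodic component and scaling limit for a class of $\nabla\phi$ systems with non-convex potential, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{48}, 819--853 (2012).

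\bibitem[CDM09]{CDM} \textsc{C.~Cotar, J.-D.~Deuschel} and \textsc{S.~M\"uller}, Strict convexity of the free energy for a class of non-convex gradient models, Commun. Math. Phys. \textbf{286}, 359--376 (2009).

\bibitem[Cra36]{Cra} \textsc{H.~Cram\'er}, \"Uber eine Eigenschaft der normalen Verteilungsfunktion, Math. Z. \textbf{41}, 405--414 (1936).

\bibitem[FrS82]{FrS} \textsc{J.~Fr\"ohlich} and \textsc{T.~Spencer}, The phase transition in the one-dimensional Ising model with $1/r^2$ interaction energy, Commun. Math. Phys. \textbf{84}, 87--101 (1982).

\bibitem[FS97]{FS97} \textsc{T.~Funaki} and \textsc{H.~Spohn}, Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model, Commun. Math. Phys. \textbf{185}, 1--36 (1997).

\bibitem[GOS01]{GOS} \textsc{G.~Giacomin, S.~Olla} and \textsc{H.~Spohn}, Equilibrium fluctuations for $\nabla\phi$ interface model, Ann. Probab. \textbf{29}, 1138--1172 (2001).

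\bibitem[HS94]{HS94} \textsc{B.~Helffer} and \textsc{J.~Sj\"ostrand}, On the correlation for Kac-like models in the convex case, J. Stat. Phys. \textbf{74}, 349--409 (1994).

\bibitem[Hil16]{Hil16} \textsc{S.~Hilger}, Scaling limit and convergence of smoothed covariance for gradient models with non-convex potential, arXiv:1603.04703.

\bibitem[Hil20]{Hil20} \textsc{S.~Hilger}, Scaling limit and strict convexity of free energy for gradient models with non-convex potential, arXiv:2005.12973.

\bibitem[NS97]{NS97} \textsc{A.~Naddaf} and \textsc{T.~Spencer}, On homogenization and scaling limit of some gradient perturbations of a massless free field, Commun. Math. Phys. \textbf{183}, 55--84 (1997).

\bibitem[She05]{She05} \textsc{S.~Sheffield}, Random surfaces, Ast\'erisque \textbf{304} (2005).

\bibitem[Wid71]{Wid} \textsc{K.-O.~Widman}, H\"older continuity of solutions of elliptic systems, Manuscripta Math. \textbf{5}, 299--308 (1971).

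\end{thebibliography}
\end{document}
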